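\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The random vortex method in three dimensions with a no-slip wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove convergence of a fully discrete random vortex method, with vortex stretching and creation of vortices at the wall, for the three-dimensional Navier-Stokes equations in bounded and exterior domains. For finite-energy data whose vorticity is a finite measure, almost surely every limit point is a global Leray-Hopf solution. As long as a strong solution exists, the error is of order one half in the time step and the total strength of the vortices stays bounded. The proof counts the slip velocity as a part of the vorticity, so that the creation rule becomes the curl of a discrete Stokes semigroup.
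\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded or an exterior domain with smooth compact boundary and outward unit normal $\nu$. Our subject is the approximation of the Navier-Stokes equations
\begin{equation*}
\begin{aligned}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\quad \dv u&=0&&\text{in }\Omega\times(0,\infty),\\
u&=0&&\text{on }\partial\Omega\times(0,\infty),\\
u&=u_0&&\text{on }\Omega\times\{t=0\},
\end{aligned}\tag{1.1}
\end{equation*}
by the random vortex method of Chorin \cite{Ch73}, \cite{Ch80}. In this method the vorticity is carried by particles which are convected, stretched and randomly displaced. Particles which cross the wall are discarded, and new ones are created on the wall to cancel the slip. Whether such a method converges for three-dimensional flows with a wall has, to our knowledge, remained open.

Functions on $\Omega$ are extended by zero, and derivatives are taken in $\R^3$ unless $\Omega$ is indicated. Let $L^2_\sigma$ be the closure in $L^2(\R^3)$ of the space $C^\infty_{c,\sigma}(\Omega)$ of solenoidal test fields, and $\PP$ the orthogonal projection onto it. We write $M$ for the finite vector measures on $\R^3$ with the total variation norm, and
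\[
K=\curl(-\Delta)^{-1},\qquad G_t=e^{t\Delta}=\Gamma_t*,\qquad G=G_h,
\]
for the Biot-Savart operator and the heat semigroup in $\R^3$. Here $h>0$ is the time step.

We start from an idea of Abe \cite{Abe}. For a half plane, he evolves measures by the operator $T(t)=\curl S(t)K$, where $S(t)$ is the Stokes semigroup and $K$ is the Biot-Savart operator of that domain. He shows that $T(t)$ is bounded in total variation, and that it is vaguely continuous at $t=0$ once the vorticity is normalized by adding the slip as a vortex sheet on the wall. In our setting, the normalized vorticity of $v\in L^2_\sigma\cap H^1(\Omega)$ is the curl of its zero extension,
\begin{equation*}
\curl v=(\curl v)|_\Omega+(v\times\nu)\,\dd S. \tag{1.2}
\end{equation*}
Applying (1.2) to $\PP Gv$, we find for $\mu=\curl v$ that
\begin{equation*}
1_\Omega G\mu+(\PP KG\mu\times\nu)\,\dd S=\curl SK\mu,\qquad S=\PP G. \tag{1.3}
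\end{equation*}
The left-hand side is the mean effect of a random walk, removal and creation. The right-hand side is a discrete form of $T(t)$, and $S$ is a self-adjoint contraction on $L^2_\sigma$. No Green matrix is needed to use (1.3).

We now define the method. It depends on $h$ and on a large number $N$. A \emph{sample} of a measure $\lambda=\mathbf e|\lambda|\in M$, $|\mathbf e|=1$, consists of $\lfloor N\|\lambda\|_M\rfloor$ vortices with independent positions $X_i$ of law $|\lambda|/\|\lambda\|_M$ and strengths $\alpha_i=\mathbf e(X_i)/N$. The state at time $nh$ is a measure $\mu_n=\sum_i\alpha_i\delta_{X_i}$, and $\mu_0$ is a sample of the normalized vorticity $\tilde\omega_0=\curl u_0$. The vortices have Gaussian cores, so that their velocity and enstrophy are
\begin{equation*}
U_n=KG\mu_n,\qquad \mathcal E_n^2=\|G_{h/2}\mu_n\|_2^2=\sum_{i,j}\alpha_i\cdot\alpha_j\,\Gamma_h(X_i-X_j). \tag{1.4}
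\end{equation*}
To continue the computation through possible singularities we use a limiter. We fix a function $R=R(h)\ge1$ with $R\to\infty$ and $R^4=o(|\log h|)$ as $h\to0$, and set
\begin{equation*}
b_n=\vartheta_nU_n,\qquad \vartheta_n=\min\{1,R/\mathcal E_n\}. \tag{1.5}
\end{equation*}
The measure $\mu_{n+1}$ is obtained in four steps.
\begin{enumerate}
\item \emph{Convection and stretching.} Replace each $(X_i,\alpha_i)$ by
\[
\bigl(X_i+hb_n(X_i),\ \alpha_i+h(\alpha_i\cdot\nabla)b_n(X_i)\bigr).
\]
Split each vortex whose strength exceeds $1/N$ in modulus into two equal ones. Call the result $\mu_n'$.
\item \emph{Slip.} Set $v_{n+1}=\PP KG\mu'_n$; that is, add to the velocity of the vortices the potential flow which cancels its normal component. Set $\sigma_{n+1}=v_{n+1}\times\nu$ on $\partial\Omega$.
\item \emph{Random walk.} Displace the vortices by independent centered Gaussian vectors of covariance $2hI$. Discard those which land outside $\Omega$.
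\item \emph{Creation.} Add an independent sample of $\sigma_{n+1}\dd S$.
\end{enumerate}
This is the creation and removal rule of \cite{Ch73} for three-dimensional vortex particles \cite{CK}. Unlike \cite{Ch80}, it does not use the Prandtl equations near the wall.

Set $U^h(t)=U_n$ for $nh\le t<(n+1)h$. By a Leray-Hopf solution we mean a weakly continuous $u:[0,\infty)\to L^2_\sigma$ which belongs to $L^2_{\rm loc}([0,\infty);H^1_0(\Omega))$ and satisfies
\begin{equation*}
\langle u(t)-u_0,\varphi\rangle=\int_0^t\langle u,\Delta\varphi+u\cdot\nabla\varphi\rangle\dd s,\qquad
\|u(t)\|_2^2+2\int_0^t\|\nabla u\|_2^2\dd s\le\|u_0\|_2^2 \tag{1.6}
\end{equation*}
for all $t\ge0$ and $\varphi\in C^\infty_{c,\sigma}(\Omega)$. Our first result is global in time.

\begin{thm}
Let $u_0\in L^2_\sigma$ and $\tilde\omega_0\in M$. Run the method with $h=1/j$ and $N\ge h^{-8}$, $j=1,2,\dots$, on a common probability space. Then almost surely, every subsequence of $\{U^h\}$ has a further subsequence which converges to a Leray-Hopf solution of (1.1), strongly in $L^2_{\rm loc}(\R^3\times[0,\infty))$ and weakly in $L^2(\R^3)$ for every $t\geq0$.
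\end{thm}

For strong solutions we obtain a rate, together with a counterpart of the $L^1$-estimate of \cite{Abe}. Let $A=-\PP\Delta$ be the Stokes operator in $\Omega$, with $D(A)=L^2_\sigma\cap H^1_0(\Omega)\cap H^2(\Omega)$.

\begin{thm}
Let $u\in C([0,T];D(A))\cap C^1([0,T];L^2_\sigma)$ solve (1.1), and let $\tilde\omega_0\in L^1$. There exist $C,c,h_0>0$ such that for $h\le h_0$ and $N\ge h^{-8}$, with probability at least $1-\exp(-ch^{-1/10})$,
\begin{align*}
\max_{nh\le T}\|U_n-u(nh)\|_2&\le Ch^{1/2},\tag{1.7}\\
\Bigl(\sum_{nh\le T}h\|\nabla U_n-\nabla u(nh)\|_2^2\Bigr)^{1/2}&\le Ch^{1/4},\tag{1.8}\\
\max_{nh\le T}\|\mu_n\|_M&\le C.\tag{1.9}
\end{align*}
On the same event, $\mu_n$ has at most $CN$ vortices and $\vartheta_n=1$ for $nh\le T$. In particular, these conclusions also hold for the method without the limiter.
\end{thm}

Neither theorem has a smallness condition or a condition on the shape or topology of $\Omega$. Theorem 1.1 admits vortex sheets and data which slip along the wall. The order $1/2$ in (1.7) cannot be improved for the linear part of the scheme (Remark 2.5).

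Without boundaries, the random vortex method converges in the plane \cite{Go}, \cite{Lo}. For $\R^3$, see \cite{BM} in the inviscid case and \cite{EP}, \cite{Fo} in the viscous case; these works concern regular solutions. With a wall, the earlier results known to us are of the following kinds. The deterministic product formula of \cite{CHMM}, which has no particles, converges in a half plane \cite{BP} and in convex planar domains \cite{Y99}, and a related planar scheme has order $1/4$ \cite{Y03}. Random creation was analyzed for a one-dimensional model \cite{Ha} and, at the level of consistency, for the vortex sheet method \cite{Pu}. Planar particle systems with births on the wall converge when the flux of vorticity is prescribed in advance \cite{JM}, \cite{GLM}. In \cite{CEQW}, convergence is shown for a different random vortex dynamics with an additional force term.

Two difficulties are specific to three dimensions. First, a sum of vortex particles is not solenoidal, so that (1.3) does not apply to it. We show that the gradient part of $\mu_n$ obeys a closed recursion, governed by a second contraction and forced only by sampling errors. Second, stretching may amplify vortices which cancel each other. They are invisible in the velocity, but they determine the sampling error. We control them by a third contraction, which acts on the unsigned strengths.

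Several tools are borrowed. The powers of $S$ form a Trotter product with a projection, as in \cite{Ka}. The limiter is that of the globally modified Navier-Stokes equations \cite{CRK}. The cancellation in Lemma 4.3 is the one familiar from the Navier-Stokes-$\alpha$ model \cite{FHT}. The corrector in Lemma 2.3 is an elliptic projection estimated by duality, as for finite elements \cite{Th}. The compactness argument is Hopf's \cite{Ho}.

We have not optimized the exponent $8$. We do not know whether Theorem 1.1 holds without the limiter, or whether (1.9) persists beyond a singular time.

Section 2 contains the linear estimates, and Section 3 treats convection and stretching. In Section 4 we derive a priori estimates of the particle system for general data. Theorems 1.1 and 1.2 are proved in Section 5. Appendix A supplies the time regularity of strong solutions.

\section{The discrete Stokes semigroup}

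This section studies the quadratic form of $I-G$. Because of the zero extension, this form penalizes slip.

\subsection{Norms and traces}
We fix $T>0$ and put $\e=h^{1/2}$. Throughout, $h$ is small and time indices are at most $T/h$. Constants, including those implicit in $\lesssim$, may depend on $\Omega$, $T$ and the data, but not on $h$ or $N$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$ and $|\cdot|_\partial$ for that of $L^2(\partial\Omega)$. For scalar or vector functions we set
\begin{gather*}
a(f,g)=h^{-1}\langle(I-G)f,g\rangle,\qquad \|f\|_+^2=\|f\|_2^2+a(f,f),\\
\|f\|_{(k)}=\|(I-h\Delta)^{k/2}f\|_2,\qquad Q=\frac1h\int_0^hG_t\,\dd t.
\end{gather*}
By Plancherel's theorem, for $0<t\le h$,
\begin{equation*}
\begin{gathered}
\|(I-G_t)f\|_2\le\e\|f\|_+\lesssim\|f\|_2,\qquad \|\nabla f\|_{(-1)}\lesssim\|f\|_+\le\|f\|_{H^1},\\
\|\nabla G_tf\|_2\lesssim(h/t)^{1/2}\|f\|_+,\qquad \|G_{h/4}f\|_{(k)}\le C_{k,l}\|f\|_{(l)}.
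\end{gathered}\tag{2.1}
\end{equation*}
We use (2.1) without further comment. We also use the classical estimate $\|w\|_{H^2(\Omega)}\lesssim\|(I+A)w\|_2$ on $D(A)$ \cite{So}, its analogue for the Dirichlet Laplacian, and Gaffney's inequality
\begin{equation*}
\|\nabla v\|_{L^2(\Omega)}\lesssim\|\curl v\|_{L^2(\Omega)}+\|v\|_2,\qquad v\in L^2_\sigma\cap H^1(\Omega). \tag{2.2}
\end{equation*}
With $\Omega_\e=\{x\in\Omega\mid \operatorname{dist}(x,\partial\Omega)<\e\}$, integration along normals gives
\begin{equation*}
|f|_\partial\lesssim\e^{-1/2}\|f\|_{L^2(\Omega_\e)}+\e^{1/2}\|\nabla f\|_{L^2(\Omega_\e)}. \tag{2.3}
\end{equation*}

\begin{prop}
Let $f\in L^2(\Omega)$ and $0<t\le h$. Then
\begin{gather*}
|f|_\partial\lesssim\e^{1/2}\bigl(\|f\|_++\|\nabla f\|_{L^2(\Omega)}\bigr)\quad\text{if }f\in H^1(\Omega),\tag{2.4}\\
|Gf|_\partial+|Qf|_\partial\lesssim\e^{1/2}\|f\|_+.\tag{2.5}
\end{gather*}
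For $w\in H^2(\Omega)\cap H^1_0(\Omega)$, set $[w]=|\partial_\nu w|_\partial+\e^{1/2}\|\Delta w\|_{L^2(\Omega)}$. Then
\begin{gather*}
|G_tw|_\partial\lesssim\e[w],\qquad \|\nabla(G-I)w\|_2\lesssim\e^{1/2}[w],\tag{2.6}\\
\Bigl|a(w,f)+\int_\Omega\Delta w\cdot f-\int_{\partial\Omega}\partial_\nu w\cdot Qf\Bigr|\le\e\|\Delta w\|_{L^2(\Omega)}\|f\|_+,\tag{2.7}\\
\Bigl|a(w,f)+\int_\Omega\Delta w\cdot f\Bigr|\lesssim\e^{1/2}[w]\,\|f\|_+.\tag{2.8}
\end{gather*}
\end{prop}

\begin{proof}
The integral of $\Gamma_h(x-\cdot)$ over $\R^3\setminus\Omega$ is bounded below for $x\in\Omega_\e$. As $f$ vanishes outside $\Omega$,
\begin{equation*}
h\,a(f,f)=\frac12\iint\Gamma_h(x-y)|f(x)-f(y)|^2\dd x\dd y\ge c\|f\|^2_{L^2(\Omega_\e)}. \tag{2.9}
\end{equation*}
Together with (2.3) this gives (2.4). It also gives $\|G_tf\|_{L^2(\Omega_\e)}\lesssim\e\|f\|_+$. Hence $|G_tf|_\partial\lesssim\e^{1/2}(h/t)^{1/2}\|f\|_+$, and (2.5) follows.

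The Laplacian of $w$ in $\R^3$ is $\ell=1_\Omega\Delta w-\partial_\nu w\,\dd S$, and $G_tw-w=\int_0^tG_s\ell\,\dd s$. By (2.3) with $s^{1/2}$ in place of $\e$, $|G_sg|_\partial\lesssim s^{-1/4}\|g\|_2$ for $s\le h$. By duality, $\|G_s\ell\|_2\lesssim s^{-1/4}[w]$. The semigroup property then yields
\[
|G_s\ell|_\partial\lesssim s^{-1/2}[w],\qquad\|\nabla G_s\ell\|_2\lesssim s^{-3/4}[w],
\]
and integration in $s$ gives (2.6). Finally, $a(w,f)=-\langle\ell,Qf\rangle$ and $\|(Q-I)f\|_2\le\e\|f\|_+$. This proves (2.7), and (2.8) follows from (2.5).
\end{proof}

\subsection{An energy estimate}
Let $\Pi=\nabla\Delta^{-1}\dv$ be the orthogonal projection onto gradients in $L^2(\R^3)$, so that $\curl K=K\curl=I-\Pi$. The three contractions of the introduction are
\begin{equation*}
S=\PP G\ \text{ on }L^2_\sigma,\qquad S_1=1_\Omega\Pi G\ \text{ on }L^2(\Omega;\R^3),\qquad S_0=1_\Omega G\ \text{ on }L^2(\Omega;\R). \tag{2.10}
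\end{equation*}
Each is a self-adjoint operator $\mathcal S$ on a closed subspace $Y$ of $L^2(\R^3)$, and $0\le\langle\mathcal Sf,f\rangle\le\langle Gf,f\rangle$ for $f\in Y$.

\begin{lem}
Let $\mathcal S$ be one of the operators (2.10). Suppose that, for $k<n$, $\theta_{k+1}=\mathcal S\theta_k+hF_k+p_k$ in $Y$ and
\[
|\langle F_k,\varphi\rangle|\le\bigl(\varrho\|\theta_k\|_2^{1/2}\|\theta_k\|_+^{1/2}+\phi_k\bigr)\|\varphi\|_+,\qquad\varphi\in Y.
\]
Then $\Theta_n^2=\max_{k\le n}\|\theta_k\|_2^2+\sum_{k\le n}h\|\theta_k\|_+^2$ satisfies
\begin{equation*}
\Theta_n^2\le Ce^{C\varrho^4}\Bigl(\|\theta_0\|_2^2+\Bigl(\sum_{k<n}\|p_k\|_2\Bigr)^2+\sum_{k<n}h\phi_k^2\Bigr). \tag{2.11}
\end{equation*}
\end{lem}

\begin{proof}
Since $\mathcal S\ge0$, we have $2\langle\mathcal S\theta_k,\theta_{k+1}\rangle\le\|\theta_k\|_2^2+\langle G\theta_{k+1},\theta_{k+1}\rangle$. Testing the recursion with $2\theta_{k+1}$ gives
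\[
(1-h)\|\theta_{k+1}\|_2^2+h\|\theta_{k+1}\|_+^2\le\|\theta_k\|_2^2+2h\langle F_k,\theta_{k+1}\rangle+2\|p_k\|_2\|\theta_{k+1}\|_2.
\]
By Young's inequality,
\[
2|\langle F_k,\theta_{k+1}\rangle|\le\tfrac14\|\theta_{k+1}\|_+^2+\tfrac14\|\theta_k\|_+^2+C\varrho^4\|\theta_k\|_2^2+C\phi_k^2.
\]
Let $D$ be the bracket in (2.11). Summing over $k$ and using $h\|\theta_0\|_+^2\lesssim\|\theta_0\|_2^2$, we obtain $\Theta_l^2\le CD+C(1+\varrho^4)\sum_{k<l}h\Theta_k^2$ for $l\le n$. The discrete Gronwall inequality gives (2.11).
\end{proof}

\subsection{Sources on the wall}
The next lemma will remove the boundary term of (2.7) from the error equation.

\begin{lem}
For $\sigma\in L^2(\partial\Omega;\R^3)$, define $r\in L^2_\sigma$ by
\begin{equation*}
\langle r,\varphi\rangle+a(r,\varphi)=\int_{\partial\Omega}\sigma\cdot Q\varphi,\qquad\varphi\in L^2_\sigma. \tag{2.12}
\end{equation*}
Then $\|r\|_+\lesssim\e^{1/2}|\sigma|_\partial$ and $\|r\|_2\lesssim\e|\sigma|_\partial$.
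\end{lem}

\begin{proof}
The first bound follows from (2.5). Let $w=(I+A)^{-1}r$, so that $[w]\lesssim\|r\|_2$. By (2.12), (2.6) and (2.8),
\[
\|r\|_2^2=\langle w,r\rangle-\int_\Omega\Delta w\cdot r=\int_{\partial\Omega}\sigma\cdot Qw-\Bigl(a(w,r)+\int_\Omega\Delta w\cdot r\Bigr)\lesssim\e|\sigma|_\partial\|r\|_2.\qedhere
\]
\end{proof}

Most of the vortices created on the wall are soon discarded. We need this fact in the following form.

\begin{lem}
For $\sigma\in L^2(\partial\Omega;\R)$ and $1\le j\le T/h$,
\begin{equation*}
\|S_0^{j-1}1_\Omega G(\sigma\dd S)\|_2\lesssim\e^{-1/2}j^{-3/4}|\sigma|_\partial. \tag{2.13}
\end{equation*}
\end{lem}

\begin{proof}
Let $f=S_0^{j-1}f_0$ with $\|f_0\|_{L^2(\Omega)}=1$, and let $\lambda=(jh)^{-1}\in[1/T,1/h]$. By duality it suffices to show $|Gf|_\partial\lesssim\e\lambda^{3/4}$. By the spectral theorem, $F=\lambda f+h^{-1}(I-S_0)f$ satisfies $\|F\|_2\le2\lambda$.

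Let $w\in H^1_0(\Omega)$ solve $\lambda w-\Delta w=F$ in $\Omega$. Then $\|w\|_{H^1}\lesssim\lambda^{1/2}$ and $\|w\|_{H^2(\Omega)}\lesssim\lambda$. Since $|\partial_\nu w|_\partial^2\lesssim\|w\|_{H^1}\|w\|_{H^2(\Omega)}$, we get $[w]\lesssim\lambda^{3/4}$. The difference $z=f-w$ satisfies
\[
\lambda\|z\|_2^2+a(z,z)=-a(w,z)-\int_\Omega z\Delta w.
\]
Hence $\|z\|_+\lesssim\e^{1/2}\lambda^{3/4}$ by (2.8). We conclude by applying (2.5) to $z$ and (2.6) to $w$.
\end{proof}

\begin{rem}
The error of $S^n$ is in general no smaller than $c\e$. Let $\Omega$ be bounded, $Aw=\lambda w$ and $\|w\|_2=1$. Rellich's identity $\int_{\partial\Omega}|\partial_\nu w|^2x\cdot\nu=2\lambda$ shows that $\partial_\nu w\not\equiv0$. From $s-(1-e^{-s})\ge\frac s2(1-e^{-s})$ and (2.9),
\[
\lambda-a(w,w)\ge\tfrac h2a(\nabla w,\nabla w)\ge c\e.
\]
For fixed $t=nh>0$, Jensen's inequality gives $\langle S^nw,w\rangle\ge(1-ha(w,w))^n\ge e^{-\lambda t}+c_t\e$.
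\end{rem}

\section{Convection and stretching}

We estimate step (1) for a fixed $n$, and omit this index. The main point is that the explicit Euler step is an exact push-forward, and therefore maps curls to curls.

\subsection{Transport operators}
Write $b=G_{h/4}\tilde b$ with $\tilde b=\vartheta KG_{3h/4}\mu$, and set
\[
\varrho=\vartheta\mathcal E,\qquad\Lambda=\|\tilde b\|_\infty+\|\nabla\tilde b\|_3,\qquad\beta=G_{h/4}|\nabla\tilde b|\ge|\nabla b|.
\]
Heat kernel estimates and Sobolev's inequality give
\begin{equation*}
\|G_{h/4}z\|_\infty+\|\nabla G_{h/4}z\|_3\lesssim\e^{-1/2}\|\nabla z\|_2,\qquad z\in H^1(\R^3). \tag{3.1}
\end{equation*}
Hence
\begin{equation*}
\|\nabla\tilde b\|_2\le\varrho\le R,\qquad\Lambda\lesssim\e^{-1/2}\varrho,\qquad\e\Lambda\lesssim\kappa:=\e^{1/2}R\to0. \tag{3.2}
\end{equation*}
Let $W$ be the transposed Jacobian matrix ${}^t(Db)$, the function $\beta$, or $0$. For each $j\ge0$,
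\begin{equation*}
\begin{gathered}
\e^j\|\nabla^jb\|_\infty+\e^j\|\nabla^jW\|_3+\e^{j+1}\|\nabla^jW\|_\infty\lesssim\Lambda,\\
\|b\|_6+\e^j\|\nabla^jW\|_2\lesssim\varrho.
\end{gathered}\tag{3.3}
\end{equation*}
In particular $h\|\nabla b\|_\infty\lesssim\kappa$. Thus all strengths remain at most $1/N$ after splitting. Moreover, $\Phi^t(x)=x+thb(x)$, $0\le t\le1$, is a diffeomorphism of $\R^3$. Composition with $\Phi^t$ and multiplication by $D\Phi^t$ are uniformly bounded on $L^p$ and for the norms $\|\cdot\|_{(k)}$, $k=0,1,2$. We set $\Phi=\Phi^1$ and
\[
\LL\psi=(I+hW)\,\psi\circ\Phi.
\]
For $W={}^t(Db)$ we denote the adjoint $\LL^*$ by $\Phi_\#$. Then $\mu'=\Phi_\#\mu$ in step (1).

\begin{prop}
For $\varphi\in L^2(\R^3)$,
\begin{align*}
|\langle G(\LL^*-I)f,\varphi\rangle|&\lesssim h\varrho\|f\|_2^{1/2}\|f\|_+^{1/2}\|\varphi\|_+,\tag{3.4}\\
|\langle G(\LL^*-I)f,\varphi\rangle|&\lesssim h\Lambda\|f\|_{(-2)}\|\varphi\|_+.\tag{3.5}
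\end{align*}
Moreover,
\begin{equation*}
\|G\LL^*f\|_2+\|KG(\Phi_\#-I)f\|_2\lesssim\|f\|_{(-2)}. \tag{3.6}
\end{equation*}
\end{prop}

\begin{proof}
By Leibniz's rule and (3.3),
\begin{equation*}
\|b\psi\|_{(k)}\lesssim\Lambda\|\psi\|_{(k)},\qquad\|W\psi\|_{(k)}\lesssim\Lambda\|\nabla\psi\|_{(k)},\qquad k=0,1,2. \tag{3.7}
\end{equation*}
In the second inequality we use $\|\nabla^jW\|_3\|\psi\|_6$ when no derivative falls on $\psi$, and $\|\nabla^jW\|_\infty$ otherwise. From
\[
(\LL-I)\psi=hW\psi\circ\Phi+h\int_0^1b\cdot(\nabla\psi)\circ\Phi^t\,\dd t
\]
we obtain
\begin{equation*}
\|(\LL-I)\psi\|_{(k)}\lesssim h\Lambda\|\nabla\psi\|_{(k)},\qquad\|(\LL-I)\psi\|_{3/2}\lesssim h\varrho\|\nabla\psi\|_2. \tag{3.8}
\end{equation*}
Taking $\psi=G\varphi$ and $k=2$ gives (3.5). Since $\e\Lambda\lesssim1$, this also bounds the first term of (3.6). For the second term we take $\psi=KG\varphi$ with $\varphi\in C_c^\infty(\R^3)$, and note that $\|\nabla\psi\|_{(2)}\lesssim\|\varphi\|_2$. Finally,
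\[
\|Gf\|_3+\e^{-1/2}\|(I-G)f\|_2\lesssim\|f\|_2^{1/2}\|f\|_+^{1/2}.
\]
We pair $Gf$ with the $L^{3/2}$-bound in (3.8), and $(I-G)f$ with the $L^2$-bound. Since $\Lambda\lesssim\e^{-1/2}\varrho$, this yields (3.4).
\end{proof}

\subsection{Transport of a normalized vorticity}
For $\varphi\in L^2(\R^3;\R^3)$ we set
\[
B\varphi=\int_0^1{}^t(D\Phi^s)\bigl((G\varphi)\circ\Phi^s\times b\bigr)\dd s.
\]

\begin{lem}
Let $v\in L^2_\sigma$. Then $\Phi_\#\curl v$ is solenoidal, and
\begin{equation*}
\langle KG\Phi_\#\curl v,\varphi\rangle=\langle Sv,\varphi\rangle+h\langle v,\curl B\varphi\rangle,\qquad\varphi\in L^2_\sigma. \tag{3.9}
\end{equation*}
Moreover,
\begin{equation*}
\begin{gathered}
\|B\varphi-G\varphi\times b\|_{(1)}\lesssim h\Lambda^2\|\varphi\|_+,\\
\|B\varphi\|_{(1)}\lesssim\Lambda\|\varphi\|_2,\qquad\|\nabla B\varphi\|_2\lesssim\Lambda\|\varphi\|_+.
\end{gathered}\tag{3.10}
\end{equation*}
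\end{lem}

\begin{proof}
The first assertion follows from ${}^t(D\Phi)(\nabla\phi)\circ\Phi=\nabla(\phi\circ\Phi)$. Direct differentiation gives
\[
\frac{\dd}{\dd s}\bigl({}^t(D\Phi^s)\psi\circ\Phi^s\bigr)=h\nabla(b\cdot\psi\circ\Phi^s)+h\,{}^t(D\Phi^s)\bigl((\curl\psi)\circ\Phi^s\times b\bigr).
\]
Take $\psi=KG\varphi$ with $\varphi\in C^\infty_{c,\sigma}(\Omega)$, so that $\curl\psi=G\varphi$. Integrating in $s$ and pairing with $\curl v$ gives (3.9). It extends to $L^2_\sigma$ by density.

With $\Psi=G\varphi$,
\[
B\varphi-\Psi\times b=\int_0^1\Bigl((\Psi\circ\Phi^s-\Psi)\times b+sh\,{}^t(Db)(\Psi\circ\Phi^s\times b)\Bigr)\dd s.
\]
The first bound in (3.10) follows from (3.7) and from (3.8), which holds equally for $\Phi^s$. The other two hold for $\Psi\times b$ by (3.7). They pass to $B\varphi$ by the first bound, since $\e\Lambda\lesssim1$.
\end{proof}

\section{A priori estimates of the particle system}

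In this section we assume only that $u_0\in L^2_\sigma$, $\tilde\omega_0\in M$ and $N\ge h^{-8}$. We estimate in turn the sampling error, the gradient part, the energy and the total variation. The last subsection combines these estimates by induction on $n$.

\subsection{The sampling error}
Set $v_0=u_0$, $g_0=0$ and $g_{n+1}=1_\Omega\Pi G\mu_n'$. Define $f_n$ and $\zeta_n$ by
\begin{equation*}
\mu_n=\curl v_n+f_n,\qquad f_n=g_n+\zeta_n. \tag{4.1}
\end{equation*}
Since $\curl v_{n+1}=(I-\Pi)G\mu_n'$ in $\Omega$, (1.2) shows that
\[
\zeta_0=\mu_0-\tilde\omega_0,\qquad\zeta_{n+1}=\mu_{n+1}-1_\Omega G\mu_n'-\sigma_{n+1}\dd S.
\]
By Lemma 3.2,
\begin{gather*}
g_{n+1}=1_\Omega\Pi G\Phi_{n\#}(g_n+\zeta_n),\tag{4.2}\\
v_{n+1}=Sv_n+hF_n+p_n,\tag{4.3}
\end{gather*}
where $p_n=\PP KG\Phi_{n\#}f_n$, and $F_n\in L^2_\sigma$ is given by $\langle F_n,\varphi\rangle=\langle v_n,\curl B_n\varphi\rangle$.

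To $\mu_n=\sum\alpha_i\delta_{X_i}$ we associate the positive measure
\[
m_n=\sum_i\max\{|\alpha_i|,(2N)^{-1}\}\,\delta_{X_i},\qquad M_n=m_n(\R^3).
\]
Then $\|\mu_n\|_M\le M_n$, and $\mu_n$ has at most $2NM_n$ vortices. Define $m_n'$ from $\mu_n'$ in the same way. Splitting does not change this measure. Hence $m'_n\le\LL_n^*m_n$, where from now on $\LL_n$ is formed with $W=\beta_n$. We set
\[
\eta_0=m_0-|\tilde\omega_0|,\qquad\eta_{n+1}=m_{n+1}-1_\Omega Gm_n'-|\sigma_{n+1}|\dd S.
\]
Fix $\chi\in C_c^\infty(\R^3)$ with $0\le\chi\le1$ and $\chi=1$ near $\partial\Omega$. Put $\|f\|_*^2=\|f\|_{(-2)}^2+\|Kf\|^2_{(-2)}$, and consider the condition
\begin{equation*}
\|\zeta_k\|_*+\|\eta_k\|_{(-2)}+|\langle\eta_k,1-\chi\rangle|\le h^{13/5}. \tag{4.4}
\end{equation*}

\begin{prop}
There is an event $\mathcal A_h$ of probability at least $1-\exp(-ch^{-1/10})$ on which (4.4) holds for $k=0$, and for every $1\le k\le T/h$ such that $M_{k-1}\le h^{-6/5}$ and $|\sigma_k|_\partial\le h^{-6/5}$.
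\end{prop}

\begin{proof}
We use Hoeffding's inequality in a separable Hilbert space \cite[Theorem 3.5]{Pi}: if $\xi_i$ are independent and centered with $\|\xi_i\|\le a_i$, then
\[
\operatorname{Prob}\Bigl(\Bigl\|\sum\xi_i\Bigr\|\ge s\Bigr)\le2\exp\Bigl(-\frac{s^2}{2\sum a_i^2}\Bigr).
\]
Condition on the history up to $\mu_{k-1}$. It determines $M_{k-1}$, $\mu'_{k-1}$ and $\sigma_k$. Suppose that the two bounds hold. Then the pair $(\zeta_k,\eta_k)$ is a sum of at most $CNh^{-6/5}$ independent centered terms, one for each old or new vortex, and of one deterministic term due to the integer part in the sample. Each term has total variation at most $C/N$.

The left-hand side of (4.4) is equivalent to a Hilbert norm, and is bounded by $Ch^{-3/4}$ times the total variation. Thus the deterministic term is negligible, and
\[
\sum a_i^2\lesssim N^{-1}h^{-6/5-3/2}\le h^{53/10}.
\]
So (4.4) fails with conditional probability at most $2\exp(-ch^{-1/10})$. The case $k=0$ is the same. We sum over $k$ and decrease $c$.
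\end{proof}

\subsection{The gradient part}

\begin{lem}
If (4.4) holds for $k\le n$, then for $k\le n$,
\begin{equation*}
\|f_k\|_*+\|p_k\|_2+\|U_k-Gv_k\|_{(1)}\lesssim h^{3/2}. \tag{4.5}
\end{equation*}
\end{lem}

\begin{proof}
We write (4.2) as
\[
g_{k+1}=S_1g_k+1_\Omega\Pi G(\Phi_{k\#}-I)g_k+1_\Omega\Pi G\Phi_{k\#}\zeta_k.
\]
Since $\|\Pi\varphi\|_+\le\|\varphi\|_+$, (3.4) applies to the second term. The third is $O(h^{13/5})$ in $L^2$ by (3.6). Lemma 2.2 and $R^4=o(|\log h|)$ give
\[
\|g_k\|_2\le Ce^{CR^4}h^{8/5}\le h^{3/2}.
\]
Hence $\|f_k\|_{(-2)}\lesssim h^{3/2}$.

Next let $z=\Pi G\Phi_{k\#}f_k$, so that $\|z\|_2\lesssim h^{3/2}$. As $Kz=0$,
\[
Kg_{k+1}=K(1_\Omega z)=-K(1_{\R^3\setminus\Omega}z).
\]
One of the two sets is bounded, and $K$ maps $L^{6/5}$ to $L^2$. Thus $\|Kg_{k+1}\|_2\lesssim h^{3/2}$, which bounds $\|f_k\|_*$. The remaining bounds follow from (3.6) and $U_k-Gv_k=KGf_k$.
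\end{proof}

\subsection{The energy inequality}

\begin{lem}
If (4.4) holds for $k<n$, then
\begin{gather*}
\|v_n\|_2^2+2\sum_{k<n}h\|\nabla Gv_k\|_2^2\le\|u_0\|_2^2+C\kappa,\qquad\sum_{k\le n}h\|v_k\|_+^2\le C,\tag{4.6}\\
|\sigma_k|_\partial\lesssim\e+\e^{1/2}(\|v_{k-1}\|_++\|v_k\|_+),\qquad1\le k\le n.\tag{4.7}
\end{gather*}
\end{lem}

\begin{proof}
Let $k<n$. We use $|\langle v,\curl\psi\rangle|\lesssim\|v\|_+\|\psi\|_{(1)}$. By (3.10), $\|F_k\|_2\lesssim\Lambda_k\|v_k\|_+$. Therefore
\[
h\|F_k\|_2^2+|\langle F_k,(S-I)v_k\rangle|\lesssim\kappa\|v_k\|_+^2.
\]
Since $b_k$ is parallel to $U_k$, we have the cancellation
\[
Gv_k\times b_k=(Gv_k-U_k)\times b_k.
\]
By (3.10), (3.7) and (4.5),
\[
|\langle F_k,v_k\rangle|\lesssim h\Lambda_k^2\|v_k\|_+^2+h^{3/2}\Lambda_k\|v_k\|_+\lesssim\kappa(\|v_k\|_+^2+1).
\]
We now square (4.3). Since $\|Sv_k\|_2\le\|Gv_k\|_2$ and $\|p_k\|_2\lesssim h\kappa$,
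\[
\|v_{k+1}\|_2^2\le\|Gv_k\|_2^2+Ch\kappa(\|v_k\|_+^2+1).
\]
The number $d_k=h^{-1}(\|v_k\|_2^2-\|Gv_k\|_2^2)$ dominates both $a(v_k,v_k)$ and $2\|\nabla Gv_k\|_2^2$. Hence
\[
\|v_{k+1}\|_2^2+(1-C\kappa)hd_k\le(1+C\kappa h)\|v_k\|_2^2+C\kappa h.
\]
This gives $\|v_n\|_2^2+\sum_{k<n}hd_k\le\|u_0\|_2^2+C\kappa$. Since also $h\|v_n\|_+^2\lesssim\|v_n\|_2^2$, (4.6) follows.

By (3.6), (4.1) and (4.5),
\[
\|\curl v_{k+1}\|_{L^2(\Omega)}\le\|G\mu_k'\|_2\lesssim\|\mu_k\|_{(-2)}\lesssim\|v_k\|_++h^{3/2}.
\]
Now (4.7) follows from (2.2) and (2.4).
\end{proof}

\subsection{The total variation}

\begin{lem}
Suppose that (4.4) holds for $k\le n$. Let $\bar\varrho,\bar\Lambda,\Sigma\ge1$ and $x_k\ge0$ satisfy
\begin{gather*}
\max_{k<n}\varrho_k\le\bar\varrho,\qquad\sum_{k<n}h\Lambda_k^2\le\bar\Lambda^2,\\
|\sigma_k|_\partial\le\e\Sigma+\e^{1/2}x_k\quad(1\le k\le n),\qquad\sum_{k=1}^nx_k^2\le\Sigma^2.
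\end{gather*}
Then
\begin{equation*}
M_n\le\|\tilde\omega_0\|_M+Ce^{C\bar\varrho^4}\bar\Lambda\Bigl(\bigl\||\tilde\omega_0|\bigr\|_{(-2)}+\bar\Lambda\Sigma\Bigr). \tag{4.8}
\end{equation*}
\end{lem}

\begin{proof}
Put $s_k=|\sigma_k|\dd S$. Define $\bar m_0=m_0$ and
\[
q_{k+1}=1_\Omega G\LL_k^*\bar m_k,\qquad\bar m_{k+1}=q_{k+1}+s_{k+1}+\eta_{k+1}.
\]
The operator $1_\Omega G\LL_k^*$ preserves order, so $m_k\le\bar m_k$ by induction. For $k\ge1$ we split $q_k=q_k'+q_k''$, where
\[
q_k'=\sum_{j=1}^{k-1}S_0^{j-1}1_\Omega Gs_{k-j}.
\]
By Lemma 2.4 and the Cauchy-Schwarz inequality,
\[
\|q_k'\|_2\lesssim\sum_{j=1}^{k-1}j^{-3/4}(\e^{1/2}\Sigma+x_{k-j})\lesssim\Sigma.
\]
By (2.3), also $\|s_k\|_{(-2)}\lesssim\e^{-1/2}|\sigma_k|_\partial\lesssim\Sigma$. The second part satisfies $\|q_1''\|_2\lesssim\|m_0\|_{(-2)}$ and
\[
q''_{k+1}=S_0q_k''+1_\Omega G(\LL_k^*-I)(q_k''+q_k'+s_k)+1_\Omega G\LL_k^*\eta_k.
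\]
We apply (3.4) to $q_k''$, (3.5) to $q_k'+s_k$, and (3.6) to $\eta_k$. Lemma 2.2 with $\phi_k=C\Lambda_k\Sigma$ then bounds $\|q''_k\|_2$. Since $(I-h\Delta)^{-1}$ has a positive kernel, we obtain
\begin{equation*}
\|m_k\|_{(-2)}\le\|\bar m_k\|_{(-2)}\le Ce^{C\bar\varrho^4}\Bigl(\bigl\||\tilde\omega_0|\bigr\|_{(-2)}+\bar\Lambda\Sigma\Bigr),\qquad k\le n. \tag{4.9}
\end{equation*}

This bounds $\langle m_n,\chi\rangle$. For the remaining mass we use that $1-\chi$ vanishes on the wall:
\begin{align*}
\langle m_{k+1},1-\chi\rangle&\le\langle m_k,\LL_kG(1-\chi)\rangle+h^{13/5}\\
&\le\langle m_k,1-\chi\rangle+\langle m_k,h\beta_k+\chi-(G\chi)\circ\Phi_k\rangle+h^{13/5}.
\end{align*}
By (3.3) and (3.8) with $W=0$,
\[
\|h\beta_k+\chi-(G\chi)\circ\Phi_k\|_{(2)}\lesssim h(\bar\varrho+\Lambda_k).
\]
We sum over $k<n$ and use (4.9) and $M_0\le\|\tilde\omega_0\|_M$. This proves (4.8).
\end{proof}

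\subsection{The induction}

\begin{thm}
On the event $\mathcal A_h$, (4.4)--(4.7) hold for all indices up to $T/h$.
\end{thm}

\begin{proof}
Suppose that (4.4) holds for $k\le n$, and that $(n+1)h\le T$. Lemma 4.3 applies up to the index $n+1$. It gives $|\sigma_{n+1}|_\partial\lesssim\e^{-1/2}$, and allows us to take $\Sigma=C\e^{-1}$ in Lemma 4.4. By (3.2) we may take $\bar\varrho=R$ and $\bar\Lambda=C\e^{-1/2}R$. Since $\||\tilde\omega_0|\|_{(-2)}\lesssim\e^{-3/2}$, (4.8) yields
\[
M_n\le Ce^{CR^4}R^2h^{-1}\le h^{-6/5}.
\]
By Proposition 4.1, (4.4) holds for $k=n+1$. Thus (4.4) holds for all indices, and Lemmas 4.2 and 4.3 give the rest.
\end{proof}

\section{Convergence to the Navier-Stokes flow}

On $\mathcal A_h$ the rest of the argument is deterministic.

\subsection{Weak solutions}

\begin{prop}
Let $\varphi\in C^\infty_{c,\sigma}(\Omega)$ and $w_k=Gv_k$. On $\mathcal A_h$,
\begin{gather*}
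\Bigl|\langle v_n-u_0,\varphi\rangle-\sum_{k<n}h\bigl(\langle v_k,\Delta\varphi\rangle+\vartheta_k\langle w_k,w_k\cdot\nabla\varphi\rangle\bigr)\Bigr|\le C_\varphi\kappa,\tag{5.1}\\
\sum_{k<n}h(1-\vartheta_k)\lesssim R^{-2}.\tag{5.2}
\end{gather*}
\end{prop}

\begin{proof}
We test (4.3) with $\varphi$. First, $\langle(S-I)v_k,\varphi\rangle=h\langle v_k,\Delta\varphi\rangle+O(h^2)$. By (3.10) and (4.5),
\[
\|B_k\varphi-\vartheta_kG\varphi\times w_k\|_{(1)}\le C_\varphi\kappa.
\]
Also $\|v_k-w_k\|_2\le\e\|v_k\|_+$ and $\|w_k\|_{H^1}\lesssim\|v_k\|_+$. Hence
\[
\langle F_k,\varphi\rangle=\vartheta_k\langle\curl w_k,G\varphi\times w_k\rangle+O(\kappa\|v_k\|_++\e\|v_k\|_+^2).
\]
As $w_k$ and $G\varphi$ are solenoidal in $\R^3$,
\[
\langle\curl w_k,G\varphi\times w_k\rangle=\langle w_k,w_k\cdot\nabla G\varphi\rangle=\langle w_k,w_k\cdot\nabla\varphi\rangle+O(h).
\]
Summing over $k$ and using (4.5) and (4.6), we obtain (5.1). By (4.1) and (4.5),
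\begin{equation*}
\mathcal E_k\lesssim\|v_k\|_++h^{3/2}. \tag{5.3}
\end{equation*}
Since $1-\vartheta_k\le\mathcal E_k^2/R^2$, (5.2) follows from (4.6).
\end{proof}

\begin{proof}[Proof of Theorem 1.1]
By the Borel-Cantelli lemma, almost surely the following holds: for every integer $T$, the event $\mathcal A_{1/j}$ occurs for all large $j$. Fix such an outcome and a subsequence. Let $v^h$ and $w^h$ be the step functions in time with values $v_k$ and $w_k$.

By (4.6) and (5.1),
\[
|\langle v^h(t)-v^h(s),\varphi\rangle|\le C_\varphi(|t-s|+\kappa),\qquad s,t\le T.
\]
The Arzel\`a-Ascoli theorem and a diagonal argument give a further subsequence and a weakly continuous $u:[0,\infty)\to L^2_\sigma$ such that $v^h(t)\rightharpoonup u(t)$ for every $t$. Since $G\to I$ strongly, also $w^h(t)\rightharpoonup u(t)$.

By (4.6), $w^h$ is bounded in $L^2(0,T;H^1(\R^3))$. So $u$ belongs to this space, and it satisfies the energy inequality by lower semicontinuity. Since $u$ vanishes outside $\Omega$, it belongs to $L^2(0,T;H^1_0(\Omega))$. This is the no-slip condition.

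For a ball $D$ and $\delta>0$, Rellich's theorem provides finitely many $\psi_l\in L^2(D)$ such that
\[
\|z\|_{L^2(D)}^2\le\delta\|z\|^2_{H^1(D)}+\sum_l|\langle z,\psi_l\rangle|^2,\qquad z\in H^1(D).
\]
We take $z=w^h(t)-u(t)$ and integrate in time. Dominated convergence gives $w^h\to u$ in $L^2(D\times(0,T))$. By (5.2) we can now pass to the limit in (5.1), and obtain the identity in (1.6). Finally, $\|U^h-w^h\|_2\lesssim h^{3/2}$ on $[0,T]$ by (4.5).
\end{proof}

\subsection{Strong solutions}
Let $u$ be as in Theorem 1.2, and set $u_k=u(kh)$ and $\omega_k=\curl u_k$. By Proposition A.1,
\begin{equation*}
\|u\|_{H^2(\Omega)}+\|\partial_tu\|_2+t\|\partial_tu\|_{H^2(\Omega)}+t\|\partial_t^2u\|_2\le C,\qquad0<t\le T. \tag{5.4}
\end{equation*}
Interpolation gives $\|\nabla\partial_tu\|_2\lesssim t^{-1/2}$ and $|\partial_\nu\partial_tu|_\partial\lesssim t^{-3/4}$. Let $r_k$ be given by (2.12) with $\sigma=-\partial_\nu u_k$. By Lemma 2.3 and linearity,
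\begin{equation*}
\|r_k\|_2+\sum_l\|r_{l+1}-r_l\|_2\lesssim\e,\qquad\|r_k\|_+\lesssim\e^{1/2}. \tag{5.5}
\end{equation*}
Set $e_k=v_k-u_k$ and $\theta_k=e_k-r_k$, and define $\Theta_n$ as in Lemma 2.2.

\begin{prop}
On $\mathcal A_h$, we have $\Theta_n^2\le Ch$ and $\vartheta_n=1$ for $nh\le T$.
\end{prop}

\begin{proof}
We have $\tilde b_k=\vartheta_kG_{3h/4}(u_k+r_k+\theta_k+Kf_k)$ and $\|u_k\|_\infty+\|\nabla u_k\|_3\le C$. By (3.1), (4.5), (5.3) and (5.5),
\begin{equation*}
\mathcal E_k\lesssim1+\|\theta_k\|_+,\qquad\Lambda_k\lesssim1+\e^{-1/2}\|\theta_k\|_+. \tag{5.6}
\end{equation*}
Since $\theta_0=-r_0$, $\Theta_0^2\le Ch$. Suppose that $\Theta_n^2\le Rh$. For $k\le n$ we then have $\mathcal E_k\lesssim R^{1/2}$. Thus $\vartheta_k=1$ for small $h$, and $b_k=U_k$. By (4.5),
\begin{equation*}
\|U_k-u_k\|_2\lesssim\|\theta_k\|_2+\e. \tag{5.7}
\end{equation*}

We derive the equation for $\theta_k$. By (1.1) and (5.4),
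\[
u_{k+1}=u_k-hAu_k+h\PP(u_k\times\omega_k)+\tau_k,\qquad\|\tau_k\|_2\lesssim h/(k+1).
\]
The boundary terms in (2.7) and (2.12) cancel, so that
\[
a(u_k+r_k,\varphi)=\langle Au_k-r_k,\varphi\rangle+O(\e\|\varphi\|_+),\qquad\varphi\in L^2_\sigma.
\]
Hence (4.3) becomes $\theta_{k+1}=S\theta_k+hF_k'+p_k'$, where
\begin{gather*}
p_k'=p_k-\tau_k+hr_k+r_k-r_{k+1},\\
\langle F_k',\varphi\rangle=\langle F_k-u_k\times\omega_k,\varphi\rangle+O(\e\|\varphi\|_+).
\end{gather*}
By (4.5) and (5.5), $\sum\|p_k'\|_2\lesssim\e$. For the nonlinear term we write
\begin{align*}
\langle F_k-u_k\times\omega_k,\varphi\rangle={}&\langle e_k,\curl B_k\varphi\rangle+\langle\omega_k,B_k\varphi-G\varphi\times b_k\rangle\\
&+\langle\omega_k,G\varphi\times(b_k-u_k)\rangle+\langle\omega_k,(G\varphi-\varphi)\times u_k\rangle.
\end{align*}
The first two terms are estimated by (3.10). The third is at most $\|\omega_k\|_3\|G\varphi\|_6\|b_k-u_k\|_2$, and the last is $O(\e\|\varphi\|_+)$. By (5.6), (5.7) and $\|\theta_k\|_2\le R^{1/2}\e$,
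\[
|\langle F_k',\varphi\rangle|\lesssim(1+\Lambda_k)(\|\theta_k\|_2+\e)\|\varphi\|_+\lesssim(\|\theta_k\|_2+\phi_k)\|\varphi\|_+,
\]
where $\phi_k=\e+(\e R)^{1/2}\|\theta_k\|_+$. We have $\sum_{k\le n}h\phi_k^2\lesssim h+\e R^2h\lesssim h$.

Lemma 2.2, applied with a constant $\varrho$, gives $\Theta_{n+1}^2\le Ch$. Here $C$ is independent of $n$ and $R$. Since $C\le R$ for small $h$, the induction closes.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
We work on $\mathcal A_h$. Proposition 5.2 gives
\begin{equation*}
\max_k\|\theta_k\|_2\lesssim\e,\qquad\sum_k\|\theta_k\|_+^2\le C. \tag{5.8}
\end{equation*}
Thus (1.7) follows from (5.7). By (2.6), (4.5) and (5.5), $\|\nabla(U_k-u_k)\|_2\lesssim\e^{1/2}+\|\theta_k\|_+$. This gives (1.8).

It remains to bound $M_n$. In $\Omega$,
\begin{align*}
\curl e_{k+1}={}&G(\Phi_{k\#}-I)\curl v_k+G\curl e_k+(G-I)\omega_k\\
&+(\omega_k-\omega_{k+1})+(I-\Pi)G\Phi_{k\#}f_k.
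\end{align*}
By (3.5), (2.6), (5.4) and (3.6), the $L^2$-norms of these five terms are at most constant multiples of $\e\Lambda_k\|v_k\|_+$, $\|e_k\|_+$, $\e^{1/2}$, $\e$ and $h^{3/2}$, respectively. Since $\|v_k\|_+\le C$ by (5.8), (2.2) and (5.6) yield
\[
\|\nabla e_{k+1}\|_{L^2(\Omega)}\lesssim\e^{1/2}+\|\theta_k\|_+.
\]
On the wall, $\sigma_{k+1}=e_{k+1}\times\nu$. Hence by (2.4),
\[
|\sigma_{k+1}|_\partial\lesssim\e+\e^{1/2}(\|\theta_k\|_++\|\theta_{k+1}\|_+).
\]
By (5.6) and (5.8), Lemma 4.4 now applies with $\bar\varrho$, $\bar\Lambda$ and $\Sigma$ independent of $h$. Moreover, $\||\tilde\omega_0|\|_{(-2)}\le\|\tilde\omega_0\|_2<\infty$. Therefore $M_n\le C$. This proves (1.9) and the bound on the number of vortices.

Finally, on $\mathcal A_h$ the methods with and without the limiter coincide up to time $T$, when they are driven by the same random variables.
\end{proof}

\appendix

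\section{Time regularity of strong solutions}

Estimates such as (5.4) are classical \cite{HR}. We include a proof to show that no compatibility condition beyond $u_0\in D(A)$ is needed.

\begin{prop}
A solution $u\in C([0,T];D(A))\cap C^1([0,T];L^2_\sigma)$ of (1.1) satisfies (5.4).
\end{prop}

\begin{proof}
By interpolation, $V=D((I+A)^{3/4})$ is embedded in $H^{3/2}(\Omega)$. Hence $\mathcal N(w)=-\PP(w\cdot\nabla w)$ is a bounded quadratic map from $V$ to $L^2_\sigma$. We complexify these spaces. For $t_0\in[0,T)$, consider
\[
w(z)=e^{-zA}u(t_0)+z\int_0^1e^{-(1-s)zA}\mathcal N(w(sz))\dd s
\]
in the sector $|\arg z|<\pi/4$, $0<|z|<\tau$. There $\|e^{-zA}\|_{L^2_\sigma\to V}\lesssim|z|^{-3/4}$. For a small $\tau$ independent of $t_0$, the contraction principle gives a uniformly bounded holomorphic $V$-valued solution. By uniqueness it extends $u(t_0+\cdot)$.

Since $u(t_0)$ is bounded in $D(A)$, $\|w(z)-u(t_0)\|_2\lesssim|z|$. Cauchy's estimate gives $\|w'\|_2+|z|\|w''\|_2\le C$ in a smaller sector. There $Aw=\mathcal N(w)-w'$ is bounded and holomorphic. A second use of Cauchy's estimate gives $\|Aw'(z)\|_2\lesssim1/z$ for small real $z>0$. Varying $t_0$, we obtain (5.4).
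\end{proof}

\end{document}
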